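\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{notat}[lemma]{Notation}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Wb}{\overline W}
\newcommand{\dist}{\operatorname{dist}}

\title{Bounds on the number of integral points of moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We extend Evertse's uniform bound for the unit equation to varieties of any dimension whose boundary is small for the fundamental group. Such an affine variety has a finite \'etale cover with at most $C^{\#S}$ $S$-integral points over every number field. We deduce that the number of smooth quartic surfaces, of smooth cubic fourfolds, and of smooth hypersurfaces of given ample class in an abelian variety of dimension at least three, with good reduction outside $S$, is polynomially bounded in the norm of $S$ and the discriminant of the field. The main tool is a gap principle which is uniform as a subvariety moves and degenerates.
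\end{abstract}

\section{Introduction}
Let $K$ be a number field and $S$ a finite set of its places, containing the archimedean ones. Faltings \cite{Fa1} and Lawrence--Venkatesh \cite{LV} prove finiteness theorems for $S$-integral points by sorting the points according to an associated $p$-adic Galois representation. For Kodaira--Parshin families, Lemos--Torzewski \cite{LT} bound the number of points with a given representation, uniformly as the base curve varies with good reduction. These arguments give poor control of the dependence on $K$ and $S$. One reason is that the representations must themselves be counted, and the precision needed to tell them apart grows with $S$.

Much more is known for the unit equation, which by Evertse \cite{Ev1} has at most $3\cdot 7^{4\#S}$ solutions over any $K$. In the language of moduli, one fixed level structure leaves at most $C^{\#S}$ elliptic curves with good reduction outside $S$. The total number is therefore polynomial in the norm of $S$; see also \cite{BS}. Similar bounds are known for problems which reduce to unit equations, such as that of binary forms \cite{BEG}.

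We prove a bound of this shape in arbitrary dimension, without using units. Let $X$ be an irreducible projective variety over $\Qb$ with an ample height $h$. Let $D$ be an effective Cartier divisor with $Y=X\setminus D$ smooth, and let $m_S$ be the proximity function of $D$. Roughly, we call $D$ \emph{thin} if in no family of subvarieties can the monodromy of the members be realised, up to finite index, near a single boundary divisor (Definition \ref{d:thin}).

\begin{theorem}\label{t:main}
Suppose that $D$ is thin and let $\epsilon>0$. There are a finite \'etale cover $\pi\colon Y'\to Y$, a number field $k$ over which all these data are defined, and a constant $C$, such that
\[\#\{x\in\pi(Y'(K)) \mid m_S(x)\ge \epsilon h(x)-\epsilon^{-1}\}\le C^{\#S}\]
for every number field $K\supseteq k$ and every $S$. In particular, if $Y$ is affine and given with an embedding in affine space, then for suitable $Y'$ and $C$ at most $C^{\#S}$ of its $S$-integral points lift to $Y'(K)$.
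\end{theorem}

Put $\mathrm N(K,S)=2|\Delta_K|\prod_{\mathfrak p\in S}\mathrm N\mathfrak p$, the product being over the finite places. We call a quantity \emph{polynomially bounded} if it is at most $\mathrm N(K,S)^c$, where $c$ depends only on $[K:\Q]$ and on the fixed geometric data.

\begin{theorem}\label{t:apps}
The number of each of the following objects over $K$ with good reduction outside $S$ is polynomially bounded.
\begin{enumerate}[i)]
\item Smooth quartic surfaces, and smooth cubic fourfolds, up to projective equivalence over $K$.
\item Smooth hypersurfaces in a fixed ample N\'eron--Severi class on a fixed abelian variety $A$ of dimension at least $3$, up to translation by $A(K)$.
\item For fixed $g\ge2$ and $\epsilon>0$, curves $\mathcal C$ of genus $g$ with $\delta(\mathcal C)\ge\epsilon h(\mathcal C)$, up to $K$-isomorphism. Here $h$ is an ample height on $\overline M_g$, and $\delta$ is the logarithm of the norm of the stable discriminant, divided by the degree of the field over which it is computed.
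\end{enumerate}
\end{theorem}

For example, the smooth quartic surfaces over $\Q$ having an integral equation of discriminant at most $B$ in absolute value fall into $O(B^c)$ classes. Finiteness in {\it i)} is due to Andr\'e \cite{An}, and in {\it iii)} to Faltings. Finiteness in {\it ii)} is the main theorem of Lawrence--Sawin \cite{LS}, who exclude certain classes in dimension $3$ and give no bound. We use their monodromy theorem, but no $p$-adic Hodge theory. We know of no earlier polynomial bound in {\it i)} or {\it ii)}, nor in {\it iii)} for general $g$.

The proof starts from an idea of Siegel: on a deep \'etale cover, a point near the boundary is near only a small part of it. Corvaja--Zannier combined this with the Subspace Theorem, and used it to count integral points on curves \cite{CZ1,CZ2}. Boundaries with many components were exploited in higher dimension in \cite{Fa2,CZ3,Le}. Induction over subvarieties of bounded degree, with a new cover at each step, appears in work of Ellenberg--Lawrence--Venkatesh \cite{ELV} and Brunebarbe--Maculan \cite{BM} on points of bounded height; see also \cite{Ch}.

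The difficulty in counting \emph{all} points is that the Subspace Theorem produces subvarieties $Z$ of uncontrolled height. Applied again to $Z$, it handles only points whose height is much larger than that of $Z$. The remaining points need an estimate with no error term depending on $Z$. This is Proposition \ref{p:local}, which we prove by working over a complete family of subvarieties, including those which have degenerated into the boundary.

We do not obtain bounds independent of $S$, nor a polynomial bound for all curves of genus $g$. Remark \ref{r:limits} explains where the method stops.

\section{Points close to subspaces}
This section contains all the Diophantine approximation that we need.

\begin{notat}
\begin{itemize}
\item Fix $\Qb\subset\C$. For a place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value on $\Q$, and extend it further to $\Qb$. Put $n_v=[K_v:\Q_v]/[K:\Q]$.
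\item Write $\|\cdot\|_v$ for the maximum norm and $h$ for the absolute logarithmic height. The height of a linear subspace is that of its Pl\"ucker point.
\item For a subspace $R\subseteq\Qb^{N+1}$ and $x\ne0$, put $\dist_v(x,R)=\inf_{y\in R}\|x-y\|_v/\|x\|_v\le1$.
\item An \emph{$M_k$-constant} is a family $(c_v)$ of non-negative reals, indexed by the places of $k$ and almost all zero. We pull it back to extensions of $k$.
\item If $\lambda_{D,v}$ is a Weil function for $D$, then $m_S=\sum_{v\in S}n_v\lambda_{D,v}$.
\end{itemize}
\end{notat}

\begin{theorem}[Evertse \cite{Ev2}]\label{t:evertse}
Given $m\ge2$ and $d\ge 1$, there is $C=C(m,d)$ with the following property. For each $v\in S$, let $L_{1v},\dots,L_{mv}$ be independent linear forms in $m$ variables, of height at most $\eta$, each with coefficients in an extension of $K$ of degree at most $d$. Then the non-zero $x\in K^m$ with $h(x)\ge \eta+C$ and
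\[\sum_{v\in S}n_v\sum_{i=1}^m\log\frac{|L_{iv}(x)|_v}{\|x\|_v}\le\sum_{v\in S}n_v\log|\det(L_{1v},\dots,L_{mv})|_v-(m+\tfrac12)h(x)-C\]
lie in at most $C^{\#S}$ proper subspaces.
\end{theorem}

The next lemma removes the lower bound on the height. Its middle step is a gap principle of the kind used by Schmidt and Evertse.

\begin{lemma}\label{l:linear}
Given $N,J,C_0$, there is $C$ with the following property. Let $\Lambda\subseteq K^{N+1}$ have dimension $m\ge2$. Let $R_1,\dots,R_J\subseteq\Qb^{N+1}$ be subspaces of dimension at most $m/2$ and height at most $C_0(h(\Lambda)+1)$, all defined over an extension of $K$ of degree at most $C_0$. Then the points $x\in\PP(\Lambda)(K)$ with
\begin{equation}\label{eq:close}
\sum_{v\in S}n_v\min_j\log\dist_v(x,R_j)\le-8h(x)+C_0
\end{equation}
lie in at most $C^{\#S}$ proper subspaces of $\Lambda$.
\end{lemma}
\begin{proof}
Put $s=\#S$. At the cost of a factor $J^s$, we may assume that the minimum at $v$ is attained at a fixed subspace $R_v$. Let $H_0\ge C_0$ and $C_1$ be large constants depending only on $N,J,C_0$.

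\emph{Small points.} There are at most $C^{[K:\Q]}\le C^{2s}$ points of $\PP^N(K)$ of height at most $H_0$ \cite{Sc1}. For the other solutions, the left side of \eqref{eq:close} is at most $-7h(x)$. A basis $x_1,\dots,x_m$ of $\Lambda$ satisfies $h(\Lambda)\le\sum h(x_i)+\log m!$. So the points with $h(x)<(h(\Lambda)-\log m!)/m$ lie in one proper subspace.

\emph{Intermediate points.} The remaining heights below $C_1(h(\Lambda)+1)$ are covered by a bounded number of intervals $[H,2H]$ with $H\ge H_0$. For a solution with height in such an interval, rounding down gives integers $a_v\ge0$ with
\[\sum_{v\in S} a_v=6s,\qquad \dist_v(x,R_v)\le\theta_v:=\exp\Bigl(-\frac{a_vH}{sn_v}\Bigr).\]
There are at most $2^{7s}$ such tuples $(a_v)$. Suppose that independent solutions $x_1,\dots,x_m$ share one. At $v\in S$, write each $x_i$ as a vector of $R_v$ plus an error, and expand $x_1\wedge\dots\wedge x_m$. Every non-zero term contains at least $m/2$ errors. Hence
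\[\|x_1\wedge\dots\wedge x_m\|_v\le \gamma_v\,\theta_v^{m/2}\prod_i\|x_i\|_v,\]
with $\gamma_v=4^mm!$ at archimedean places and $\gamma_v=1$ elsewhere. The same holds outside $S$ with $\theta_v=1$. Summing over all places gives
\[0\le h(\Lambda)\le 2mH-3mH+\log(4^mm!),\]
which is false for $H_0$ large. So each tuple accounts for one proper subspace.

\emph{Large points.} Choose $m$ coordinates which identify $\Lambda$ with $K^m$. The forms vanishing on $R_j$ have a basis whose coefficients are, up to sign, ratios of Pl\"ucker coordinates. Choose $\lceil m/2\rceil$ of them which are independent on $\Lambda$, and complete them to a basis with coordinate functions. Only boundedly many numbers occur as coefficients and determinants of these bases, or as entries of the map $K^m\to\Lambda$. Each has height $O(h(\Lambda)+1)$ and degree at most $C_0$ over $K$. Their total contribution to Theorem \ref{t:evertse} is therefore $O(h(\Lambda)+1)$, uniformly in $S$. The left side of the inequality there is at most $-\frac{7m}2h(x)+O(h(\Lambda)+1)$. For $C_1$ large, that theorem thus applies to all solutions with $h(x)\ge C_1(h(\Lambda)+1)$.
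\end{proof}

\section{Boundaries in families}
Let $X,D,Y$ be as in the introduction. A \emph{test family} consists of a smooth connected complex projective variety $\Wb$ and morphisms
\[X\overset{\varphi}{\longleftarrow}\Wb\longrightarrow \overline T.\]
We require that the second map is surjective with connected general fibre, that $\varphi$ is non-constant on that fibre, and that $\varphi^*D$ is a divisor with simple normal crossings support. Put $W=\varphi^{-1}(Y)$ and let $F$ be a general fibre of $W\to\overline T$. The image $\Pi$ of $\pi_1(F)$ is a normal subgroup of $\pi_1(W)$.

For a component $E$ of $\varphi^*D$, let $\Gamma_E\subseteq\pi_1(W)$ be the image of the fundamental group of a punctured tubular neighbourhood of a dense Zariski open subset of $E$. It is defined up to conjugacy, and it centralises the meridian $\gamma_E$.

\begin{defn}\label{d:thin}
The test family is \emph{thin at $E$} if, for every $q$, there is a finite quotient $G$ of $\pi_1(Y(\C))$ in which the images of $\Pi$ and $\Gamma_E$ satisfy
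\[[\Pi_G:\Pi_G\cap\Gamma_{E,G}]\ge q.\]
It is \emph{thin} if this holds for all $E$. We call $D$ \emph{thin} if every test family is thin.
\end{defn}

The index does not decrease when $G$ is refined, so one quotient can serve for all $E$. To interpret it, let $Y'\to Y$ be the corresponding cover, and let $\Wb'$ be the normalisation of $\Wb$ in a component of $W\times_YY'$. By Abhyankar's lemma, the prime divisors of $\Wb'$ above $E$ are pairwise disjoint. Since $\Pi$ is normal, the index is the length of every $\Pi_G$-orbit of these divisors. Note that $E$ need not dominate $\overline T$.

\begin{lemma}\label{l:criteria}
Each of the following implies thinness at $E$.
\begin{enumerate}[i)]
\item Under some homomorphism from $\pi_1(Y(\C))$ to a residually finite group, $\gamma_E$ has infinitely many $\Pi$-conjugates.
\item For some representation $\pi_1(Y(\C))\to\mathrm{GL}_r(\Z)$, a subspace of $\C^r$ is stable under $\Gamma_E$ but under no finite index subgroup of $\Pi$.
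\end{enumerate}
\end{lemma}
\begin{proof}
For {\it i)}, take a finite quotient in which $q$ of the conjugates remain distinct. For {\it ii)}, the Zariski closure $\mathbf H$ of the image of $\Gamma_E$ is defined over $\Q$ and stabilises the subspace. So there are $g_1,\dots,g_q\in\Pi$ with $g_i^{-1}g_j\notin\mathbf H$ for $i\ne j$. For each pair, choose an integral polynomial vanishing on $\mathbf H$ but not at $g_i^{-1}g_j$. Now reduce the representation modulo a large prime.
\end{proof}

\section{Three moduli spaces}\label{s:examples}
We begin with curves. Let $Y$ be a component of the moduli scheme of curves of genus $g\ge 2$ with level $3$ structure. Let $X$ be the normalisation of $\overline M_g$ in $Y$, and $D$ the pullback of a Cartier multiple of the boundary.

\begin{prop}\label{p:curves}
This divisor $D$ is thin.
\end{prop}
\begin{proof}
A power of $\gamma_E$ maps to a non-trivial multitwist in the mapping class group, which is residually finite \cite{Gr}. If $\gamma_E$ had finitely many $\Pi$-conjugates there, a finite index subgroup of $\Pi$ would preserve the underlying multicurve. A finite cover of a curve in $F$ would then carry a non-isotrivial family whose monodromy preserves a multicurve. This is impossible by a theorem of Shiga; see \cite[\S3]{Mc}. Now apply Lemma \ref{l:criteria} {\it i)}.
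\end{proof}

Next let $A$ be an abelian variety of dimension $n\ge3$ and $M$ a very ample line bundle on it. The singular members of $X=|M|$ form a hypersurface $D$ \cite[\S1]{LS}. For $H\in|M|$, put $e(H)=(-1)^{n-1}\chi_{\mathrm{top}}(H)$. We use three known results.
\begin{enumerate}[(a)]
\item For a perverse sheaf $P$ on $A$, we have $H^i(A,P\otimes\chi)=0$ for $i\ne0$ and all characters $\chi$ of $\pi_1(A)$ outside a proper closed subset \cite{KW}.
\item For an irreducible $Z\subsetneq A$ with local Euler obstruction $\mathrm{Eu}_Z$, the Euler integral $g(Z)$ of $(-1)^{\dim Z}\mathrm{Eu}_Z$ is the degree of the conormal Gauss map \cite{FK}. It is non-negative, and positive if $Z$ has finite stabiliser \cite[\S2]{JKLM}.
\item Consider a family of smooth ample hypersurfaces $H_t\subset A$ over a smooth connected base. Suppose that its geometric generic member has trivial stabiliser and is not a translate of a constant hypersurface. Then, for torsion $\chi$ outside a proper closed subset, every finite index subgroup of the monodromy group acts irreducibly on $H^{n-1}(H_t,\chi)$. Indeed, the algebraic monodromy group contains the derived connected Tannaka group, which is simple and acts irreducibly \cite[\S\S3--4]{LS}, \cite[Thm.\ A and \S4]{JKLM}.
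\end{enumerate}

\begin{lemma}\label{l:euler}
If $H_0\in|M|$ is singular and $H\in|M|$ is smooth, then $0<e(H_0)<e(H)$.
\end{lemma}
\begin{proof}
Let $\Theta$ be the reduced divisor underlying $H_0$; it is ample. Put $\mathcal F=\OO(\Theta)\otimes\mathcal J((1-\eta)\Theta)$, where $\mathcal J$ is the multiplier ideal and $\eta>0$ is small. By Nadel vanishing, no twist of $\mathcal F$ by $\mathrm{Pic}^0(A)$ has higher cohomology. So all twists have the same $h^0$, which is positive because the Fourier--Mukai transform of $\mathcal F$ is non-zero. For unitary $\chi$, these sections are the logarithmic $n$-forms with values in $\chi$, and they inject into $H^n(A\setminus H_0,\chi)$. For $\chi\ne1$, that group is dual to $H^{n-1}(H_0,\chi^{-1})$. As $\C_{H_0}[n-1]$ is perverse, (a) gives $e(H_0)>0$.

Let $\mu$ be the stalkwise Euler characteristic of the perverse sheaf of vanishing cycles of a local equation of $H_0$. This sheaf is non-zero at singular points. Hence $\mu=\sum m_Z(-1)^{\dim Z}\mathrm{Eu}_Z$, with $m_Z\ge0$ not all zero. Take $H$ very general. The formula of Parusi\'nski--Pragacz \cite{PP} identifies $e(H)-e(H_0)$ with the Euler integral of $\mu$ over $A\setminus H$. Since $\mathrm{Eu}_Z$ restricts to $\mathrm{Eu}_{Z\cap H}$ on $H$, we obtain
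\[e(H)-e(H_0)=\sum m_Z\bigl(g(Z)+g(Z\cap H)\bigr).\]
Each bracket is positive by (b). This is clear if $\dim Z\le1$. If $\dim Z\ge2$, suppose that the very general $Z\cap H$ is stable under a non-zero abelian subvariety. Then so is $Z$. But $H$ meets every coset of that subvariety, so it would contain $Z$.
\end{proof}

\begin{prop}\label{p:abelian}
The discriminant $D\subset|M|$ is thin.
\end{prop}
\begin{proof}
Take a test family, and let $H_0$ be the divisor given by a general point of $E$. Let $I\subset A$ be the finite stabiliser of the general member $H_t$. All members descend to $A/I$. Only finitely many translates of a divisor lie in $|M|$, so (c) applies to the family $H_t/I$ over $F$. For a torsion character $\chi$ of $\pi_1(A/I)$, consider the specialisation map
\[H^{n-1}(H_0/I,\chi)\longrightarrow H^{n-1}(H_t/I,\chi).\]
Its image is stable under $\Gamma_E$. Over a disc transverse to $E$, the total space is a hypersurface in a manifold, so its vanishing cycles are perverse. By (a), for general $\chi$ the map is injective, with source and target of dimensions $e(H_0)/\#I$ and $e(H_t)/\#I$. By Lemma \ref{l:euler}, the image is non-zero and proper. By (c), it is stable under no finite index subgroup of $\Pi$.

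Finally, if $\chi^r=1$, then the target is a summand over $W$ of $H^{n-1}([r]^{-1}H_t,\C)$. The latter comes from an integral local system on $Y$, so Lemma \ref{l:criteria} {\it ii)} applies.
\end{proof}

Lastly, let $Y$ be a component of the moduli space of smooth quartic surfaces, or of smooth cubic fourfolds, with a neat level structure. It is a smooth affine variety, finite \'etale over the moduli stack \cite{JL}. Let $X$ be its closure in a projective space and $D$ the hyperplane section at infinity. The period map identifies $Y(\C)$ with $\Gamma\backslash(\mathcal D\setminus\mathcal H)$. Here $\mathcal D$ is a domain of type IV, $\Gamma$ is a neat arithmetic group, and $\mathcal H$ is a locally finite union of hyperplane sections \cite{Hu,SD,La,Lo}. In this case $D$ need not be thin, but the exceptions are very special.

\begin{prop}\label{p:K3}
If a test family is not thin, then the closure $\Sigma$ of $\varphi(W)$ in $Y$ is a surface, and $\varphi(F)$ is a curve. Moreover, a finite \'etale cover of the normalisation of $\Sigma$ maps to a projective curve of genus at least $2$, non-constantly on each component of the preimage of $\varphi(F)$.
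\end{prop}
\begin{proof}
For a smooth connected variety $B$ over $Y$, let $U_B$ be the complex span of the period lines $H^{2,0}$ over its universal cover. (For cubic fourfolds we twist to weight $2$.) By \cite[Prop.\ 1.13]{De}, the cohomology over $B$ is a direct sum of complex variations of Hodge structure with irreducible monodromy. The line $H^{2,0}$ lies in one of them, which must be $U_B$. Applying this to finite covers of $B$, we see that $U_B$ is irreducible under the connected algebraic monodromy group.

We claim that $\Gamma_E$ stabilises a non-zero proper subspace of $U_W$. The image of $\gamma_E$ in $\Gamma$ is unipotent. If it acts non-trivially on $U_W$, take its fixed subspace. Otherwise it fixes a point of $\mathcal D$, and so is trivial. The period map then extends over a dense open subset of $E$, with values in $\mathcal H$. The periods along $E$ span a $\Gamma_E$-stable subspace lying in one hyperplane of $\mathcal H$. That hyperplane does not contain $U_W$, which proves the claim.

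The connected monodromy group of $W$ is semisimple, and that of $F$ is normal in it. So $U_W=U_1\otimes U_2$, where the latter group acts irreducibly on $U_1$ and trivially on $U_2$. If $\dim U_2=1$, then the family is thin by Lemma \ref{l:criteria} {\it ii)}. Suppose that $\dim U_2\ge2$. We have $U_F=U_1\otimes\ell_2$ for a line $\ell_2$. So the periods have the form $\ell_1\otimes\ell_2$, where $\ell_1$ varies along $F$, while $\ell_2$ is constant along $F$ but not on $W$.

At a very general point, the Hodge cocharacter normalises the connected monodromy group, and so grades each $U_i$. The top pieces are the lines $\ell_i$, so each $U_i$ has at least two weights. But $U_W$ has at most three consecutive weights, and the extreme ones have multiplicity one. Hence $\dim U_1=\dim U_2=2$, and $U_W$ contains $H^{0,2}$. By irreducibility, $U_W$ is then real, of signature $(2,2)$. The periods fill an open subset of $\mathcal D\cap\PP(U_W)$, a product of two half planes with coordinates $\ell_1,\ell_2$.

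Thus $\Sigma$ is totally geodesic. By \cite[Thm.\ 4.3]{Mo}, its normalisation is open in the quotient of this product by a lattice. The lattice is reducible, because an infinite subgroup of it acts trivially on $\ell_2$. So a finite \'etale cover of the normalisation is open in a product of two hyperbolic curves. After a further cover, the first has genus at least $2$, and we project to it.
\end{proof}

\section{Reduction steps}
We now derive both theorems from one local estimate. Fix a very ample line bundle $L$ on $X$. After changing $\epsilon$, we may assume that $h\ge0$ is a height for $L$. We enlarge $k$ whenever finitely many objects over $\Qb$ need to be defined over it.

Let $T$ be an irreducible variety over $\Qb$ parametrising distinct irreducible subvarieties $Z_t\subseteq X$ of dimension $e\ge1$, none contained in $D$. Compactifying and resolving the total space gives a test family, whose general fibre is birational to $Z_t$.

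\begin{prop}\label{p:local}
Suppose that this test family is thin, and let $\tau\ge1$ be an integer. After shrinking $T$, there exist
\begin{itemize}
\item a finite \'etale cover $\pi\colon Y'\to Y$,
\item an embedding in $\PP^N$, by a power $\pi^*L^\kappa$, of the normalisation $X'$ of $X$ in $Y'$,
\item constants $J,C_0$ and an $M_k$-constant $(c_v)$,
\end{itemize}
with the following property. Let $t\in T(\Qb)$, let $Z'$ be a component of $\pi^{-1}(Z_t\cap Y)$, and let $\Lambda\subseteq\Qb^{N+1}$ be its span. Then there are subspaces $R_1,\dots,R_J$ of dimension at most $\frac12\dim\Lambda$ such that:
\begin{enumerate}[i)]
\item they have height at most $C_0(h(\Lambda)+1)$, and are defined over an extension of $k(\Lambda)$ of degree at most $C_0$;
\item for every place $v$ of $\Qb$ and every $x'\in Z'(\Qb)$,
\[\min_j\log\dist_v(x',R_j)\le-\tau\kappa\,\lambda_{D,v}(\pi(x'))+c_v.\]
\end{enumerate}
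\end{prop}

The essential point is that $c_v$ does not depend on $t$.

\begin{proof}[Proof of Thm.\ \ref{t:main} assuming Prop.\ \ref{p:local}]
We prove the following by descending induction on $e$. There are a cover of $Y$ and constants $C,d$ such that, for all $K\supseteq k$ and $S$, the points counted in the theorem lie on at most $C^{\#S}$ irreducible subvarieties of $X$ of dimension at most $e$ and degree at most $d$. This is trivial for $e=\dim X$, and the case $e=0$ is the theorem.

Assume it for some $e\ge1$. The irreducible subvarieties of dimension $e$ and degree at most $d$ which meet $Y$ form a bounded family. By Noetherian induction, they split into finitely many families, to each of which Proposition \ref{p:local} applies with $\tau\ge8/\epsilon$ and no further shrinking. Replace the cover by one which also dominates the finitely many covers so obtained. This choice is independent of $K$ and $S$.

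Let $Z$ be one of these subvarieties. A point $x\in Z$ which is being counted lifts to a $K$-point $x'$ on one of boundedly many components $Z'$. If these lifts do not span $\Lambda$, they lie in one proper subspace. Otherwise $\Lambda$ is defined over $K$. Since $h(x')=\kappa h(x)+O(1)$, we have
\[\sum_{v\in S}n_v\min_j\log\dist_v(x',R_j)\le-\tau\kappa\,m_S(x)+O(1)\le-8h(x')+O(1).\]
By Lemma \ref{l:linear}, the lifts lie in at most $C^{\#S}$ hyperplanes not containing $Z'$. The images of these hyperplane sections in $X$ have bounded degree and dimension less than $e$. This completes the induction.

If $Y$ is affine, its $S$-integral points satisfy $h\le c\,m_S+c$ for a constant $c$ independent of $K$ and $S$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{t:apps}]
Call a Galois extension $K'/K$ \emph{admissible} if it contains $k$, has bounded degree, and is unramified outside $S$ and a fixed finite set of primes. Let $S'$ be the set of its places above these and $S$. The usual bound on the different shows that $\mathrm N(K',S')$ is polynomially bounded. Hence so are $C^{\#S'}$ and, by \cite{Sc2}, the number of admissible extensions.

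In cases {\it i)} and {\it iii)}, any finite \'etale cover $Y'\to Y$ is finite \'etale over the moduli stack. It spreads out as such away from finitely many primes. So an object with good reduction outside $S$ gives a point of $Y'(K')$ for some admissible $K'$, whose image in $Y$ is $S'$-integral. Objects with the same image in $Y(K')$ become isomorphic over $K'$. Both $\mathrm{Gal}(K'/K)$ and the automorphism groups have bounded order, so there are boundedly many such objects. It therefore suffices to count these images for each $K'$.

In case {\it iii)}, $\delta(\mathcal C)$ is, up to a constant factor and a bounded error, the contribution of the finite places to $m_{S'}$. So Proposition \ref{p:curves} and Theorem \ref{t:main} give the result.

In case {\it i)}, we repeat the induction above for integral points. The only change occurs for a family which is not thin. By Proposition \ref{p:K3}, its members are curves on a fixed surface $\Sigma$. The cover and the map to a curve $\mathcal B$ given there are rigid, and so are defined over a number field. After shrinking the family, each member meets the non-normal locus of $\Sigma$ in boundedly many points, and its preimage maps to $\mathcal B$ with fibres of bounded size. The other integral points of the member lift to that cover over admissible extensions $K''/K'$. Now $\#\mathcal B(K'')\le c^{1+\rho}$, where $\rho$ is the Mordell--Weil rank of the Jacobian and $c$ depends only on $\mathcal B$ and $[K'':\Q]$ \cite{DGH}. By $2$-descent and the standard bound on class numbers, $\rho=O(\log 2|\Delta_{K''}|)$. So each member contributes a polynomially bounded number of points, as required.

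In case {\it ii)}, fix a line bundle $M_0$ in the given class, and let $M=[3]^*M_0$, which is very ample. Let $H$ be a hypersurface to be counted. The polarisation $A\to A^\vee$ is a fixed isogeny, so $H+a\in|M_0|$ for some $a\in A(K')$ with $K'$ admissible. Then $[3]^*(H+a)$ is an $S'$-integral point of the affine variety $|M|\setminus D$. After enlarging $K'$ admissibly, it lifts to the cover given by Proposition \ref{p:abelian} and Theorem \ref{t:main}. So the number of pairs $(K',H+a)$ is polynomially bounded. Any other hypersurface with the same pair has the form $H+b$ with $b\in A(K')$. It is determined up to $A(K)$ by the cocycle $\sigma\mapsto\sigma b-b$. This cocycle takes values in the kernel of the polarisation, so there are boundedly many possibilities.
\end{proof}

\section{Local argument}
It remains to construct the subspaces $R_j$. We write line bundles additively and omit pullbacks.

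\begin{proof}[Proof of Prop.\ \ref{p:local}]
\emph{Choice of the cover.} Write $\varphi^*D=E_1+\dots+E_r$, where the $E_i$ are positive multiples of distinct prime divisors. If $r=0$, then $\lambda_{D,v}$ is bounded on the family by an $M_k$-constant, and $R_1=0$ suffices. Otherwise put $\nu=r\tau$. Choose a line bundle $P$ on $\Wb$ such that $P-L$ is globally generated, and such that $P$ and all $P-\nu E_i$ are ample. Let $\overline F$ be a general fibre of $\Wb\to\overline T$, and choose
\[q>2\,(P^e\cdot\overline F)/(L^e\cdot\overline F).\]
Take a quotient $G$ as in Definition \ref{d:thin} for this $q$ and all $E_i$, and let $Y'$ be the corresponding cover. Note that $P$ was chosen before $G$.

We may treat the components of $W\times_YY'$ one at a time. Let $\Wb'$ be the normalisation of $\Wb$ in one of them; it maps to $X'$. Each component of a general fibre of $\Wb'\to\overline T$ has stabiliser $\Pi_G$ and has degree $|\Pi_G|$ over $\overline F$. It maps birationally onto the closure of one of the varieties $Z'$.

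Let $B$ be the closure of the set of these components in the Hilbert scheme of $\Wb'$. It is an irreducible projective variety. The universal family $p\colon\mathcal W\to B$ is flat with integral generic fibre, so $\mathcal W$ is integral. The group $\Pi_G$ acts on $\mathcal W$ over $B$. Since $\Wb'\to\Wb$ is finite, ample line bundles on $\Wb$ pull back to $p$-ample ones.

\emph{Choice of $\kappa$.} For large $\kappa$, the sheaf $p_*\OO(\kappa P)$ is locally free of rank
\[\rho=|\Pi_G|\,(P^e\cdot\overline F)\,\kappa^e/e!+O(\kappa^{e-1}),\]
and $R^1p_*\OO(\kappa P-\kappa\nu E_i)=0$ for all $i$. Embed $X'$ by a basis $s_0,\dots,s_N$ of $H^0(X',\kappa L)$. Let $\Lambda_b$ be the span of the image of $\mathcal W_b$. For large $\kappa$ and generic $b$, this span cuts out that image on $X'$, and it has dimension
\[m=|\Pi_G|\,(L^e\cdot\overline F)\,\kappa^e/e!+O(\kappa^{e-1}).\]
Fix $\kappa$ so large that all of this holds and $\rho/q\le m/2$.

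\emph{The subspaces.} The pullback of $E_i$ to $\Wb'$ is a sum of pairwise disjoint Cartier divisors $Q$, each with irreducible support. Pull these back to $\mathcal W$, and put
\[\mathcal G_Q=p_*\bigl(\OO(\kappa P)|_{\kappa\nu Q}\bigr).\]
The vanishing of $R^1p_*$ gives, for each $i$, a surjection
\[p_*\OO(\kappa P)\longrightarrow\bigoplus_{Q\text{ above }E_i}\mathcal G_Q.\]
Summands in one $\Pi_G$-orbit are isomorphic $\OO_B$-modules, and each orbit has length at least $q$. Consequently, at \emph{every} point of $B$, the fibre of $\mathcal G_Q$ has dimension at most $\rho/q\le m/2$.

By Nakayama's lemma, $B$ has a finite affine open cover $(B_\alpha)$ such that each $\mathcal G_Q$ is generated over $B_\alpha$ by at most $m/2$ sections. Lift them to sections $f_l$ of $\kappa P$ on $p^{-1}(B_\alpha)$. Let $\sigma$ run through a finite set of sections generating $P-L$. For each triple $(\alpha,Q,\sigma)$, we can write
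\begin{equation}\label{eq:expand}
\sigma^\kappa s_j=\sum_l a_{jl}f_l+u_Q^{\kappa\nu}w_j\qquad(0\le j\le N).
\end{equation}
Here $a_{jl}\in\OO(B_\alpha)$, $u_Q$ is the canonical section of $\OO(Q)$, and $w_j$ is a section of $\kappa P-\kappa\nu Q$ on $p^{-1}(B_\alpha)$. For $b\in\bigcap B_\alpha$, let $R_{\alpha,Q,\sigma}(b)$ be the column span of the matrix $(a_{jl}(b))$. These are our subspaces, and they have dimension at most $m/2$.

\emph{Proof of i).} The rational map $b\mapsto\Lambda_b$ is generically finite, because $\Lambda_b$ determines $Z_t$. So on a dense open subset of $B$, the degree $[k(b):k(\Lambda_b)]$ is bounded and $h(b)=O(h(\Lambda_b)+1)$. Moreover, $h(a_{jl}(b))=O(h(b)+1)$. Shrink $T$ so that all the relevant $b$ lie in this open set and in every $B_\alpha$, and satisfy $\dim\Lambda_b=m$.

\emph{Proof of ii).} Fix $i$. Cover $\mathcal W$ by finitely many affine open sets $U$ on which all the line bundles above are trivial. We may arrange that each $U$ lies over some $B_\alpha$, that some $\sigma$ is a unit on it, and that some $u_Q$ is a local equation for $E_i$ on it. On $U$, we can write $1=\sum g_js_j$ with $g_j$ regular.

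As $\mathcal W$ is projective, there is an $M_k$-constant $(c_v)$ with the following property \cite[\S2.2, \S2.6]{BG}. For every $v$ and every $y\in\mathcal W(\Qb)$, some $U$ contains $y$, and the finitely many regular functions under consideration on $U$ have absolute value at most $\exp(c_v)$ at $y$. We include among these the $g_j$, the $\sigma^{-\kappa}w_j$, and those needed to compare $-\log|u_Q|_v$ with $\lambda_{E_i,v}$. Let $y$ lie above $x'\in Z'$, and put $b=p(y)$. After enlarging $(c_v)$, equation \eqref{eq:expand} gives
\[\log\dist_v\bigl(x',R_{\alpha,Q,\sigma}(b)\bigr)\le-\kappa\nu\,\lambda_{E_i,v}(y)+c_v.\]
Finally, $\sum_i\lambda_{E_i,v}(y)=\lambda_{D,v}(\pi(x'))$ up to an $M_k$-constant. Choosing the $i$ with the largest term, and recalling that $\nu=r\tau$, we obtain {\it ii)}.
\end{proof}

\begin{remark}\label{r:limits}
The method sees only points whose proximity to the boundary is a positive proportion of their height. This is automatic for integral points of an affine variety. For $g\ge3$, however, $M_g$ contains complete curves, and this is the source of the hypothesis in Theorem \ref{t:apps} {\it iii)}.

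The moduli space of smooth hypersurfaces of degree $d\ge3$ in $\PP^n$ is affine. Theorem \ref{t:main} would therefore give the Shafarevich conjecture, with a polynomial bound, for any $(d,n)$ for which its boundary is thin. We have not been able to analyse these boundaries in general, and Proposition \ref{p:K3} shows that subvarieties with a product structure require a separate argument.
\end{remark}

\end{document}
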